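\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
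\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{On the irrationality of $p$-adic zeta values\\ of weight $O(\sqrt{p})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Lai, Lupu and Sprang provides, for each prime $p\geqslant 5$, an irrational $p$-adic zeta value $\zeta_p(i)$ of odd weight $i\leqslant p+p/\log p+5$.
We reduce this bound to the order of its square root: for every prime $p$, at least one of the numbers $\zeta_p(i)$ with $i$ odd and $3\leqslant i\leqslant 7200\sqrt{p}$ is irrational.
We also bound from below the degree of the field generated by the first $p$-adic zeta values.
In place of linear forms in zeta values, the proof uses the Taylor coefficients of the $p$-adic beta function.
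\end{abstract}

\section{Introduction}

Euler evaluated the Riemann zeta function $\zeta(s)=\sum_{n\geqslant 1}n^{-s}$ at the positive even integers in terms of $\pi$.
The arithmetic study of its values at odd integers began with Ap\'ery's proof \cite{Ape1979} that $\zeta(3)\notin\Q$.
Ball and Rivoal \cite{BR2001,Riv2000} showed that the odd zeta values span a $\Q$-vector space of infinite dimension, and Zudilin \cite{Zud2001} showed that the four numbers $\zeta(5),\zeta(7),\zeta(9),\zeta(11)$ are not all rational.
In September 2026, Fauzan \cite{Fau2026} posted a proof that $\zeta(5)\notin\Q$, based on Hankel determinants.
Quantitative refinements of the Ball--Rivoal theorem can be found in \cite{Fis2021,FLSZ2026}.

For a prime $p$ and an integer $i\geqslant 2$, the $p$-adic counterpart of $\zeta(i)$ is the Kubota--Leopoldt value
\[
\zeta_p(i)=\lim_{r\to\infty}\zeta\big(i-(p-1)p^r\big)\in\Q_p .
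\]
We call $i$ its \emph{weight}.
The values of even weight are zero.
Those of odd weight are expected to be irrational, although it is not even known that $\zeta_p(3)\neq 0$ for all $p$.

Individual values have been treated only for very small primes.
Calegari \cite{Cal2005} proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational, and Beukers \cite{Beu2008} gave a second proof.
The case of $\zeta_2(5)$ is due to Calegari, Dimitrov and Tang \cite{CDT2025} and to Lai, Sprang and Zudilin \cite{LSZ2025}.
Kilani has applied Fauzan's method to $\zeta_2(7)$ and $\zeta_3(5)$; see \cite[\S 1]{Lai2026}.
For an arbitrary prime $p$, Sprang \cite{Spr2020} proved that infinitely many of the $\zeta_p(i)$ are irrational, and Lai and Sprang \cite{LS2023} improved the lower bound for their number.

It is then natural to ask how far one has to go, in terms of $p$, to meet the first irrational value.
For the Hurwitz values $\zeta_p(i,1/p)$ a large prime is an advantage \cite{KP2026}, but for $\zeta_p(i)$ it is an obstacle.
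As far as we know, the best published answer for large $p$ is the one in \cite{LLS2025}, which we quote in its simplified form.

\begin{theorem*}[Lai--Lupu--Sprang, 2025]
If $p\geqslant 5$ is prime, then $\zeta_p(i)\notin\Q$ for some odd $i$ with $3\leqslant i\leqslant p+p/\log p+5$.
\end{theorem*}

The sharper form of this theorem also has a bound $(1+o(1))p$.
Here we lower the exponent of $p$ from $1$ to $1/2$, and we allow number fields in place of $\Q$.

\begin{theorem}\label{main_thm}
Let $p$ be a prime and let $d$ be a positive integer with $d\leqslant \sqrt{p}/600$.
Then the numbers
\[
\zeta_p(i),\qquad i \text{ odd},\quad 3\leqslant i\leqslant 7200\,d\sqrt{p},
\]
are not all contained in a number field of degree at most $d$.
\end{theorem}

For instance, the $p$-adic zeta values of weight at most $p$ generate a field whose degree over $\Q$ exceeds $\sqrt p/7200$ (or is infinite).
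The case $d=1$, together with the earlier results for $p<600^2$, gives the following statement.

\begin{corollary}\label{main_cor}
For every prime $p$, at least one of the numbers $\zeta_p(i)$ with $i$ odd and $3\leqslant i\leqslant 7200\sqrt{p}$ is irrational.
\end{corollary}

We have not tried to optimize the constant.
As it stands, the bound is smaller than $p$ once $p>5.2\cdot 10^7$.

Let us explain where the square root comes from.
In \cite{LLS2025}, linear forms in $1$ and the zeta values of weight at most $s$ are obtained from a rational function with $n$ poles of order $s$.
Their constant terms involve harmonic sums of length $pn$.
The denominators of these sums are controlled by giving the rational function $(p-1)n$ zeros, and this forces $s$ to be at least about $p$.

We use the hypothesis in a non-linear way.
If the zeta values of weight at most $s$ are rational, then so are the Taylor coefficients of order at most $s$ of the $p$-adic beta function
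\[
\frac{\Gamma_p(pt_1)\Gamma_p(pt_2)}{\Gamma_p(pt_1+pt_2)}.
\]
This function has two variables, so about $s^2$ derivatives are available.
After multiplying it by Pochhammer symbols of length at most $n$, we form a matrix of size $\asymp s^2n^4$ whose entries, suitably normalized, are integers of size $s^{O(n)}$.
In the $p$-adic topology, a derivative is very close to a finite difference of high order.
When we replace the derivatives by finite differences of order $O(n)$, the functional equation of $\Gamma_p$ and the contiguity relation of the beta function make the rank drop to $O(pn^4)$.
It is essential that $p$ occurs here only to the first power.
If $s^2$ is a large multiple of $p$, the determinant is therefore too small $p$-adically to be non-zero.
On the other hand, we show that it does not vanish modulo an auxiliary prime.

Several ingredients have precedents.
The use of Hankel-type determinants follows Zudilin \cite{Zud2017} and Fauzan \cite{Fau2026}; see \cite{FLSZ2026,Lai2026} for later applications and for references to Brown's multivariate versions.
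Fischler \cite{Fis2021} already exploited denominators of size $s^{O(n)}$ instead of $e^{sn}$.
An auxiliary prime is used for non-vanishing in \cite{LS2023,Lai2026}.
Attaching two independent integer shifts to each gamma factor, as we do in Definition \ref{def:R}, is modelled on Dwork's two-variable $p$-adic gamma function \cite{Dwo1983}.

The paper is organized as follows.
In \S\ref{sec:Prelim}, we give an irrationality criterion for matrices and relate the $p$-adic zeta values to the gamma function.
In \S\ref{sec:Beta}, we introduce a family of beta functions and prove two relations among them.
In \S\ref{sec:Matrices}, we define the matrices $M_\ell$, and in \S\ref{sec:Nonvanishing} we show that they are invertible.
The arithmetic, $p$-adic and Archimedean estimates occupy \S\ref{sec:Arithmetic}, \S\ref{sec:padic} and \S\ref{sec:Archimedean}.
They are combined in \S\ref{sec:proof}.

\section{Preliminaries}
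\label{sec:Prelim}

Until the end of \S\ref{sec:Archimedean}, $p\geqslant 5$ is a fixed prime.
We normalize $|p|_p=p^{-1}$ and write $v_q$ for the valuation at a prime $q$.

\subsection{An irrationality criterion}

An invertible matrix with small integral entries cannot be $p$-adically close to a matrix of low rank.

\begin{lemma}\label{lem:criterion}
Let $K\subset\Q_p$ be a number field of degree at most $d$, with ring of integers $\cO_K$.
Let $M$ be an $N\times N$ matrix over $\cO_K$ with $\det M\neq0$, and let $0<\varepsilon\leqslant 1\leqslant Q$.
Suppose that:
\begin{enumerate}
\item[\textup{(1)}] every entry of $M$ has absolute value at most $Q$ under every embedding $K\to\mathbb{C}$;
\item[\textup{(2)}] $M=M'+M''$ over $\Q_p$, where $\rank M'\leqslant N/2$ and every entry of $M''$ has $p$-adic absolute value at most $\varepsilon$.
\end{enumerate}
Then $\varepsilon^{1/2}(NQ)^d\geqslant 1$.
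\end{lemma}

\begin{proof}
The matrices $M$ and $M''$ have entries in $\Z_p$, hence so has $M'$.
Expand $\det(M'+M'')$ by multilinearity in the rows.
A term with more than $N/2$ rows from $M'$ vanishes, so $|\det M|_p\leqslant\varepsilon^{N/2}$.
The norm $\mathcal N$ of $\det M$ from $K$ to $\Q$ is a non-zero integer with $|\mathcal N|\leqslant (NQ)^{dN}$.
Since $\mathcal N/\det M\in\cO_K\subset\Z_p$, we have $|\det M|_p\geqslant|\mathcal N|_p\geqslant (NQ)^{-dN}$.
\end{proof}

\subsection{Volkenborn integrals}

We need the Volkenborn integral only for power series $f(u)=\sum_k c_ku^k$ with $c_k\to 0$ in $\Q_p$; see \cite[Ch.~5, \S 5]{Rob2000}.
For these it is given by
\[
\int_{\Z_p}f(u)\,\mathrm{d}u=\sum_{k\geqslant0}c_kB_k,
\]
where the Bernoulli numbers satisfy $|B_k|_p\leqslant p$.
In particular, it is continuous for the norm $\max_k|c_k|_p$.
It satisfies
\begin{equation}\label{eq:translation}
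\int_{\Z_p}\big(f(u+1)-f(u)\big)\,\mathrm{d}u=f'(0).
\end{equation}
The $p$-adic zeta values have the representation (see \cite[\S 2.3]{LLS2025})
\begin{equation}\label{eq:zeta}
p^i\zeta_p(i)=\frac{1}{i-1}\sum_{j=1}^{p-1}\int_{\Z_p}\Big(u+\frac jp\Big)^{1-i}\mathrm{d}u\qquad(i\geqslant2).
\end{equation}
The function $(pu+j)^{1-i}$ is a power series in $pu$ with coefficients in $\Z_p$, so its integral lies in $\Z_p$.
Hence \eqref{eq:zeta} gives
\begin{equation}\label{eq:zeta_val}
v_p(\zeta_p(i))\geqslant-1-v_p(i-1).
\end{equation}

\subsection{The $p$-adic gamma function}

Put $\rho:=p^{1/2}$.
For a power series $f=\sum_\alpha c_\alpha\bt^\alpha$ over $\Q_p$ in one or two variables, set
\[
\|f\|:=\sup_\alpha|c_\alpha|_p\,\rho^{|\alpha|}.
\]
The series with $|c_\alpha|_p\rho^{|\alpha|}\to0$ form a Banach algebra for this norm.
We denote it by $\cA_1$ or $\cA_2$, according to the number of variables.
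Since $\rho>1$, translations of the variables by integers act on it isometrically.

Define
\[
L(t):=\sum_{i\geqslant 2}(-1)^i\zeta_p(i)\frac{(pt)^i}{i},\qquad g(t):=\exp L(t).
\]
Up to an exponential factor, $g(t)$ is Morita's gamma function $\Gamma_p(pt)$.
We use only the following two classical properties, which we derive directly from \eqref{eq:zeta}.

\begin{lemma}\label{lem:gamma}
We have $g\in\cA_1$ and $\|g-1\|<1$.
Moreover, there is a constant $c\in\Q_p^\times$ such that
\[
g(t+1)=c\,g(t)\prod_{j=1}^{p-1}(pt+j).
\]
\end{lemma}

\begin{proof}
Recall that $\zeta_p(2)=0$.
For $i\geqslant3$ we have $v_p(i(i-1))\leqslant(i-3)/2$, because $p\geqslant5$.
By \eqref{eq:zeta_val}, the term of index $i$ in $L$ has norm at most
\[
p^{1+v_p(i(i-1))-i/2}\leqslant p^{-1/2},
\]
and this norm tends to $0$ as $i\to\infty$.
Thus $L\in\cA_1$ and $\|L\|<p^{-1/(p-1)}$, which proves the first assertion.

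For $1\leqslant j\leqslant p-1$, let $f_j(u):=\log_p(1+pu/j)$, where $\log_p$ is the $p$-adic logarithm.
For fixed $t\in\Z_p$ we have
\[
\sum_{i\geqslant2}\frac{(-1)^i}{i-1}\Big(\frac{t}{u+j/p}\Big)^{i-1}=\log_p\Big(1+\frac{pt}{pu+j}\Big)=f_j(u+t)-f_j(u).
\]
As a series of power series in $u$, the left side converges uniformly in the coefficients, so we may integrate term by term.
By \eqref{eq:zeta},
\[
L'(t)=\sum_{j=1}^{p-1}\int_{\Z_p}\big(f_j(u+t)-f_j(u)\big)\,\mathrm{d}u .
\]
Now \eqref{eq:translation} yields $L'(t+1)-L'(t)=\sum_j p/(pt+j)$ for $t\in\Z_p$.
Therefore the unit $g(t+1)g(t)^{-1}\prod_j(pt+j)^{-1}$ of $\cA_1$ has derivative zero, and it is constant.
\end{proof}

\section{Beta functions}
\label{sec:Beta}

We use the Pochhammer symbol with an arbitrary integer index:
\[
(w)_k:=w(w+1)\cdots(w+k-1),\qquad (w)_{-k}:=\frac1{(w-1)(w-2)\cdots(w-k)}\qquad(k\geqslant0).
\]
Then $(w)_{j+k}=(w)_j(w+j)_k$ for all $j,k\in\Z$, as rational functions of $w$.
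For a triple $\bw=(w_1,w_2,w_3)$ and $\bx\in\Z^3$, write
\[
|\bw|:=w_1+w_2+w_3,\qquad(\bw)_{\bx}:=(w_1)_{x_1}(w_2)_{x_2}(w_3)_{x_3}.
\]
No absolute values are taken in $|\bw|$.
If $\be_1,\be_2,\be_3$ is the standard basis of $\Z^3$, then
\begin{equation}\label{eq:contiguity}
(\bw)_{\bx+\be_1}+(\bw)_{\bx+\be_2}+(\bw)_{\bx+\be_3}=\big(|\bw|+|\bx|\big)(\bw)_{\bx}.
\end{equation}

Our functions depend on two variables $\bt=(t_1,t_2)$, and we always put $t_3:=-t_1-t_2$.

\begin{definition}\label{def:R}
Let $\cB(\bt):=g(t_1)g(t_2)g(t_3)$.
For $\bx,\by\in\Z^3$, set
\[
P_{\bx,\by}(\bt):=\prod_{\nu=1}^3 t_\nu\,(1+pt_\nu)_{x_\nu}(1-t_\nu)_{y_\nu},\qquad R_{\bx,\by}(\bt):=\cB(\bt)P_{\bx,\by}(\bt).
\]
\end{definition}

Since $L$ is odd, $\cB=g(t_1)g(t_2)/g(t_1+t_2)$ is the beta function of the introduction.
We have $\cB(\mathbf 0)=1$, and its Taylor coefficients of order at most $s$ are polynomials over $\Q$ in the $\zeta_p(i)$ with $i\leqslant s$.
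In general, $R_{\bx,\by}$ lies in the field of fractions of $\cA_2$.
If $\bx,\by\in\Z_{\geqslant0}^3$, then $P_{\bx,\by}\in\Z[\bt]$, and Lemma \ref{lem:gamma} gives
\begin{equation}\label{eq:norm_R}
R_{\bx,\by}\in\cA_2,\qquad\|R_{\bx,\by}\|\leqslant\rho^{|\by|+3}.
\end{equation}

The first relation converts a translation of the variables into a change of the indices.

\begin{lemma}\label{lem:shift}
Let $\bx,\by,\bh\in\Z^3$ with $|\bh|=0$.
Then
\[
R_{\bx,\by}(t_1+h_1,t_2+h_2)=R_{\bx+p\bh,\,\by-\bh}(t_1,t_2).
\]
\end{lemma}

\begin{proof}
For $x,y\in\Z$, put $\gamma_{x,y}(t):=g(t)\,t\,(1+pt)_x(1-t)_y$.
We have
\[
(1+pt)_{x+p}=(1+pt)_{p-1}\cdot p(t+1)\cdot(1+p+pt)_x,\qquad(-t)_y=-t\,(1-t)_{y-1}.
\]
Together with Lemma \ref{lem:gamma}, these identities give $\gamma_{x,y}(t+1)=-(c/p)\,\gamma_{x+p,\,y-1}(t)$.
Hence $\gamma_{x,y}(t+h)=(-c/p)^h\gamma_{x+ph,\,y-h}(t)$ for all $h\in\Z$.
Apply this to the three factors of $R_{\bx,\by}=\prod_\nu\gamma_{x_\nu,y_\nu}(t_\nu)$.
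The constants cancel because $|\bh|=0$.
\end{proof}

The second relation involves only one of the two indices at a time.
Let $z_1,z_2,z_3$ be indeterminates, and write $\bz^{\bx}:=z_1^{x_1}z_2^{x_2}z_3^{x_3}$ and $\sigma:=z_1+z_2+z_3$.

\begin{lemma}\label{lem:line}
Let $n\geqslant1$, and let $F=\sum_{\bx}c_{\bx}\bz^{\bx}\in\Q_p[z_1^{\pm1},z_2^{\pm1},z_3^{\pm1}]$ be homogeneous of degree $n-3$ and divisible by $\sigma^n$.
Then, for every $\by\in\Z^3$,
\[
\sum_{\bx}c_{\bx}R_{\bx,\by}=0\qquad\text{and}\qquad\sum_{\bx}c_{\bx}R_{\by,\bx}=0.
\]
\end{lemma}

\begin{proof}
Let $\bw$ be one of the triples $(1+pt_\nu)_\nu$ and $(1-t_\nu)_\nu$.
In both cases $|\bw|=3$.
Let $\lambda$ be the $\Q_p$-linear map with $\lambda(\bz^{\bx})=(\bw)_{\bx}$.
We have to show that $\lambda(F)=0$.
By \eqref{eq:contiguity}, $\lambda(\sigma f)=(3+\deg f)\lambda(f)$ for every homogeneous Laurent polynomial $f$.
Write $F=\sigma^nf$ with $f$ homogeneous of degree $-3$.
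Then $\lambda(\sigma f)=0$, and by induction $\lambda(\sigma^nf)=0$.
\end{proof}

\section{Matrices}
\label{sec:Matrices}

Fix an integer $m$ with $1\leqslant m<p$, and put
\[
D:=6m+3,\qquad s:=2D=12m+6,\qquad K:=\Q\big(\zeta_p(i):3\leqslant i\leqslant s\big)\subset\Q_p.
\]
\emph{From here to the end of \S\ref{sec:Archimedean}, we assume that $K$ is a number field.}
Let $\ell>p$ be an auxiliary prime, and put
\[
n:=3(m+1)\ell.
\]
All asymptotic notation refers to $\ell\to\infty$, the other parameters being fixed.

Consider the sets
\begin{align*}
\Delta&:=\{\xi\in\Z_{\geqslant0}^3:|\xi|=m\},\\
H&:=\big\{\br\in\{0,1,\ldots,\ell-1\}^3:|\br|=3(\ell-1)/2\big\},\\
\Omega&:=\{\ell\xi+\br:\xi\in\Delta,\ \br\in H\}.
\end{align*}
The triangle $\Delta$ has $\binom{m+2}{2}$ points and the hexagon $H$ has $(3\ell^2+1)/4$ points.
An element of $\Omega$ determines $\xi$ and $\br$, so $\#\Omega\geqslant\frac38(m+1)^2\ell^2=n^2/24$.
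The rows and columns of our matrix are indexed by
\[
I:=\{0,1,\ldots,m\}^2\times\Omega\times\Omega.
\]
Its size $N:=\#I$ satisfies
\begin{equation}\label{eq:size}
N\geqslant\frac{(m+1)^2n^4}{576},\qquad N=O(n^4).
\end{equation}

For $\ba=(a_1,a_2)\in\Q^2$, define the truncated Taylor operator
\[
\cD_{\ba}:=\sum_{j=0}^{D}\frac1{j!}\Big(a_1\frac{\partial}{\partial t_1}+a_2\frac{\partial}{\partial t_2}\Big)^j .
\]
If $[\bt^\alpha]f$ denotes the coefficient of $\bt^\alpha$ in $f$, then, in multi-index notation,
\begin{equation}\label{eq:DD}
(\cD_{\bb}\cD_{\ba}f)(\mathbf 0)=\sum_{|\alpha|,|\beta|\leqslant D}\binom{\alpha+\beta}{\alpha}\ba^\alpha\bb^\beta\,[\bt^{\alpha+\beta}]f .
\end{equation}
This expression involves only Taylor coefficients of order at most $s$.
It equals $f(\ba+\bb)$ when $f$ is a polynomial of degree at most $D$.
For $\bk=(k_1,k_2)\in\{0,1,\ldots,m\}^2$, put
\[
\ba_{\bk}:=\Big(-\frac{k_1}p,\;k_2\Big),\qquad\bb_{\bk}:=\Big(\frac{k_1+1}p,\;-k_2-1\Big).
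\]

\begin{definition}\label{def:M}
Let $M_\ell$ be the matrix whose entry in row $(\bk,\bu,\bv)\in I$ and column $(\bk',\bu',\bv')\in I$ is
\[
\big(\cD_{\ell\bb_{\bk'}}\cD_{\ell\ba_{\bk}}R_{\bx,\by}\big)(\mathbf 0),
\]
where
\begin{equation}\label{eq:xy}
\bx=\bu+\bu'+m\ell\,\be_1,\qquad\by=\bv+\bv'+m\ell\,\be_2 .
\end{equation}
\end{definition}

By \eqref{eq:DD}, the entries of $M_\ell$ lie in $K$.
Every $\bu\in\Omega$ has $|\bu|=\delta:=m\ell+3(\ell-1)/2$.
Therefore the triples in \eqref{eq:xy} satisfy
\begin{equation}\label{eq:degree}
\bx,\by\in\Z_{\geqslant0}^3,\qquad|\bx|=|\by|=2\delta+m\ell=n-3 .
\end{equation}

\section{Non-vanishing}
\label{sec:Nonvanishing}

We show that $M_\ell$ is invertible by reducing it modulo $\ell$.
The zeta values disappear in the reduction, and what remains is block triangular.
The diagonal blocks are handled by the following lemma.

\begin{lemma}\label{lem:dirichlet}
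Let $\bw\in\Q^3$.
Suppose that $|\bw|>0$ and that no $w_\nu$ belongs to $\{0,-1,\ldots,1-m\}$.
Then the matrix $T(\bw):=\big((\bw)_{\xi+\xi'}\big)_{\xi,\xi'\in\Delta}$ is invertible.
\end{lemma}

\begin{proof}
We have $(\bw)_{\xi+\xi'}=(\bw)_\xi\,(\bw+\xi)_{\xi'}$, and $(\bw)_\xi\neq0$ by hypothesis.
For $j\geqslant 0$, let $V_j$ be the span of the functions
\[
\Delta\to\Q,\qquad\xi\mapsto(\bw+\xi)_\eta\qquad(\eta\in\Z_{\geqslant0}^3,\ |\eta|=j).
\]
It suffices to prove that $V_m$ contains every function on $\Delta$.
By \eqref{eq:contiguity},
\[
\sum_{\nu=1}^3(\bw+\xi)_{\eta+\be_\nu}=\big(|\bw|+m+|\eta|\big)(\bw+\xi)_\eta\qquad(\xi\in\Delta).
\]
The scalar on the right is positive, so $V_j\subset V_{j+1}$.
Thus $V_m=V_0+\cdots+V_m$ contains all polynomial functions of $\xi$ of degree at most $m$.
In particular, for each $\eta\in\Delta$ it contains $\prod_\nu\binom{\xi_\nu}{\eta_\nu}$, which is the indicator function of $\eta$ on $\Delta$.
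\end{proof}

Let $M_0$ be the matrix indexed by $\{0,1,\ldots,m\}^2\times\Delta\times\Delta$ whose entry in row $(\bk,\xi,\eta)$ and column $(\bk',\xi',\eta')$ is $P_{\bX,\bY}(\ba_{\bk}+\bb_{\bk'})$, where
\begin{equation}\label{eq:XY}
\bX=\xi+\xi'+m\be_1,\qquad\bY=\eta+\eta'+m\be_2 .
\end{equation}
This matrix has entries in $\Z[1/p]$ and does not depend on $\ell$.

\begin{lemma}\label{lem:M0}
We have $\det M_0\neq0$.
\end{lemma}

\begin{proof}
At the point $\bt=\ba_{\bk}+\bb_{\bk'}$ we have
\[
pt_1=1+k_1'-k_1,\qquad t_2=k_2-k_2'-1 .
\]
If $k_1>k_1'$, then $pt_1\in\{0,-1,\ldots,1-m\}$.
Since $X_1\geqslant m$, the factor $t_1(1+pt_1)_{X_1}$ of $P_{\bX,\bY}$ vanishes.
If $k_2>k_2'$, then $t_2\in\{0,1,\ldots,m-1\}$.
Since $Y_2\geqslant m$, the factor $t_2(1-t_2)_{Y_2}$ vanishes.
Hence $M_0$ is block triangular when the pairs $\bk$ are ordered lexicographically.

In a diagonal block we have $\bk=\bk'$, so that $(t_1,t_2,t_3)=(1/p,\,-1,\,1-1/p)$ and
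\[
(1+pt_\nu)_\nu=(2,\,1-p,\,p),\qquad(1-t_\nu)_\nu=(1-1/p,\,2,\,1/p).
\]
The block is therefore the Kronecker product
\[
t_1t_2t_3\cdot (m+1)!^{\,2}\cdot T(m+2,\,1-p,\,p)\otimes T(1-1/p,\,m+2,\,1/p).
\]
As $m<p$, Lemma \ref{lem:dirichlet} applies to both factors.
\end{proof}

\begin{lemma}\label{lem:nonvanishing}
We have $\det M_\ell\neq0$ for every sufficiently large prime $\ell$.
\end{lemma}

\begin{proof}
Let $\cO$ be the ring of elements of $K$ that are integral at every prime above $\ell$.
Take $\ell$ so large that $\det M_0\in\cO^\times$ and that the Taylor coefficients of $\cB$ of order at most $s$ lie in $\cO$.
Then, up to order $s$, the series $\cB(\ell\bt)$ is congruent to $1$ modulo $\ell\cO$.

Consider an entry of $M_\ell$, and write
\[
\bu=\ell\xi+\br,\quad\bu'=\ell\xi'+\br',\quad\bv=\ell\eta+\tilde\br,\quad\bv'=\ell\eta'+\tilde\br'
\]
with $\xi,\xi',\eta,\eta'\in\Delta$ and $\br,\br',\tilde\br,\tilde\br'\in H$.
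With the notation \eqref{eq:xy} and \eqref{eq:XY},
\[
\bx=\ell\bX+\br+\br',\qquad\by=\ell\bY+\tilde\br+\tilde\br',\qquad|\bX|=|\bY|=3m .
\]
For an integer $x\geqslant0$, separating the multiples of $\ell$ gives
\begin{equation}\label{eq:lucas}
(1+\ell w)_x=\ell^{\lfloor x/\ell\rfloor}\,(1+w)_{\lfloor x/\ell\rfloor}\prod_{\substack{1\leqslant j\leqslant x\\ \ell\nmid j}}(j+\ell w).
\end{equation}
Thus $P_{\bx,\by}(\ell\bt)$ is divisible in $\Z[\bt]$ by $\ell^E$, where
\[
E:=3+\sum_{\nu=1}^3\Big(\Big\lfloor\frac{x_\nu}\ell\Big\rfloor+\Big\lfloor\frac{y_\nu}\ell\Big\rfloor\Big)\geqslant3+|\bX|+|\bY|=D .
\]
Equality holds if and only if all coordinates of $\br+\br'$ and $\tilde\br+\tilde\br'$ are at most $\ell-1$.
Each of these two triples has sum $3(\ell-1)$, so $E=D$ is equivalent to
\begin{equation}\label{eq:nocarry}
\br+\br'=\tilde\br+\tilde\br'=(\ell-1,\ell-1,\ell-1).
\end{equation}
For $x=\ell X+\ell-1$, the last product in \eqref{eq:lucas} is congruent to $(-1)^{X+1}$ modulo $\ell$ by Wilson's theorem.
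Under \eqref{eq:nocarry}, the six signs multiply to $(-1)^{6m+6}=1$.
We conclude that, modulo $\ell\Z[\bt]$,
\[
\ell^{-D}P_{\bx,\by}(\ell\bt)\equiv
\begin{cases}
P_{\bX,\bY}(\bt)&\text{if \eqref{eq:nocarry} holds},\\
0&\text{otherwise}.
\end{cases}
\]

By \eqref{eq:DD}, the corresponding entry of $\ell^{-D}M_\ell$ is the value at $\mathbf 0$ of
\[
\cD_{\bb_{\bk'}}\cD_{\ba_{\bk}}\Big(\cB(\ell\bt)\cdot\ell^{-D}P_{\bx,\by}(\ell\bt)\Big).
\]
The coordinates of $\ba_{\bk}$ and $\bb_{\bk'}$ lie in $\Z[1/p]\subset\cO$, and $\deg P_{\bX,\bY}=D$.
So this entry lies in $\cO$.
Modulo $\ell\cO$, it equals $P_{\bX,\bY}(\ba_{\bk}+\bb_{\bk'})$ if \eqref{eq:nocarry} holds, and $0$ otherwise.
In other words,
\[
\ell^{-D}M_\ell\equiv M_0\otimes J\otimes J\pmod{\ell\cO},
\]
where $J$ is the permutation matrix of the involution $\br\mapsto(\ell-1,\ell-1,\ell-1)-\br$ of $H$.
The determinant of the right side is a unit of $\cO$, and the lemma follows.
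\end{proof}

\section{Arithmetic properties}
\label{sec:Arithmetic}

The entries of $M_\ell$ can be as large as about $n!^2$, but most of this size is a common factor.
Define the positive rational number
\begin{equation}\label{eq:Phi}
\Phi_n:=\prod_{\substack{q\leqslant n/s,\ q\neq p\\ q\text{ prime}}}q^{\lceil 2n/q\rceil-(s+6)\lfloor\log n/\log q\rfloor}.
\end{equation}
Note that $|\Phi_n|_p=1$.

\begin{lemma}\label{lem:P_arith}
Let $\bx,\by$ satisfy \eqref{eq:degree}, and let $|\alpha|\leqslant s$.
Then $\Phi_n^{-1}\,[\bt^\alpha]P_{\bx,\by}\in\Z$.
\end{lemma}

\begin{proof}
Since $P_{\bx,\by}\in\Z[\bt]$, it is enough to consider a prime $q$ occurring in \eqref{eq:Phi}.
Write
\begin{equation}\label{eq:P_product}
P_{\bx,\by}(\bt)=\prod_{\nu=1}^3x_\nu!\,y_\nu!\;\cdot\;\prod_{\nu=1}^3\bigg(t_\nu\prod_{j=1}^{x_\nu}\Big(1+\frac{pt_\nu}j\Big)\prod_{j=1}^{y_\nu}\Big(1-\frac{t_\nu}j\Big)\bigg).
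\end{equation}
We have $v_q(x!)\geqslant\lfloor x/q\rfloor\geqslant(x+1)/q-1$.
By \eqref{eq:degree}, the product of the six factorials has valuation at least $2n/q-6$.
The coefficient of $\bt^\alpha$ in the remaining product is a sum of fractions whose denominators are products of at most $s$ integers from $[1,n]$.
Hence
\[
v_q\big([\bt^\alpha]P_{\bx,\by}\big)\geqslant\Big\lceil\frac{2n}q\Big\rceil-6-s\Big\lfloor\frac{\log n}{\log q}\Big\rfloor\geqslant v_q(\Phi_n).\qedhere
\]
\end{proof}

Choose a positive integer $A$, independent of $\ell$, such that $Ap^{-s}[\bt^\alpha]\cB\in\cO_K$ whenever $|\alpha|\leqslant s$.
Put
\[
\widehat M_\ell:=A\,\Phi_n^{-1}M_\ell .
\]

\begin{lemma}\label{lem:integrality}
The entries of $\widehat M_\ell$ lie in $\cO_K$.
\end{lemma}

\begin{proof}
By \eqref{eq:DD}, an entry of $M_\ell$ is a linear combination of the products $[\bt^\alpha]\cB\cdot[\bt^\beta]P_{\bx,\by}$ with $|\alpha|+|\beta|\leqslant s$, with coefficients in $p^{-s}\Z$.
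Now apply Lemma \ref{lem:P_arith}.
\end{proof}

\section{$p$-adic norm}
\label{sec:padic}

In this section, we approximate $\widehat M_\ell$ by a matrix whose rank, divided by $n^4$, is bounded independently of $m$.
For $\bu,\bv\in\Z^3$, consider the vector of functions
\[
\bR_{\bu,\bv}:=\big(R_{\bu+\bu'+m\ell\be_1,\ \bv+\bv'+m\ell\be_2}\big)_{(\bu',\bv')\in\Omega\times\Omega}.
\]
The next lemma is the key step.
It concerns a family of $\asymp G^2n^4$ vectors, and shows that they span a space of dimension only $O(pG^2n^2)$ when $G\geqslant n$.

\begin{lemma}\label{lem:rank}
Let $G\geqslant n$ be an integer.
Let $\mathcal V_G\subset\cA_2^{\Omega\times\Omega}$ be the $\Q_p$-linear span of the vectors
\[
\bR_{\bu,\bv}(t_1+h_1,t_2+h_2),\qquad\bu,\bv\in\Omega,\quad h_1,h_2\in\Z_{\geqslant0},\quad h_1+h_2\leqslant G .
\]
Then
\[
\dim\mathcal V_G\leqslant n^2\Big(pG+\frac n2\Big)\Big(2G+\frac n2\Big).
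\]
\end{lemma}

\begin{proof}
Let $W_k\subset\Q_p[z_1,z_2,z_3]$ be the space of homogeneous polynomials of degree $k$.
For $k\geqslant n$, the quotient $W_k/\sigma^nW_{k-n}$ is spanned by the products $z_1^iz_2^{k-i-j}\sigma^j$ with $0\leqslant j<n$ and $0\leqslant i\leqslant k-j$.
So its dimension is at most $n(k+1)$.
Consider the following spaces of homogeneous Laurent polynomials of degree $\delta$:
\begin{align*}
U&:=z_3^{-pG}\,W_{\delta+pG},& U_0&:=z_3^{-pG}\sigma^nW_{\delta+pG-n},\\
V&:=(z_1z_2)^{-G}\,W_{\delta+2G},& V_0&:=(z_1z_2)^{-G}\sigma^nW_{\delta+2G-n}.
\end{align*}
By \eqref{eq:degree} we have $\delta+1\leqslant n/2$, and therefore
\[
\dim U/U_0\leqslant n\Big(pG+\frac n2\Big),\qquad\dim V/V_0\leqslant n\Big(2G+\frac n2\Big).
\]

Define a $\Q_p$-linear map $\Theta$ on $U\otimes V$ by $\Theta(\bz^{\bu}\otimes\bz^{\bv}):=\bR_{\bu,\bv}$.
If $F\in U_0$ and $\bu'\in\Omega$, then $F\bz^{\bu'+m\ell\be_1}$ is homogeneous of degree $2\delta+m\ell=n-3$ and divisible by $\sigma^n$.
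By Lemma \ref{lem:line}, $\Theta$ vanishes on $U_0\otimes V$.
For the same reason, it vanishes on $U\otimes V_0$.
Thus $\Theta$ factors through $(U/U_0)\otimes(V/V_0)$.

It remains to see that $\mathcal V_G$ lies in the image of $\Theta$.
Take one of its generators, and put $\bh:=(h_1,h_2,-h_1-h_2)$.
Then $\bz^{\bu+p\bh}\in U$ and $\bz^{\bv-\bh}\in V$, and Lemma \ref{lem:shift} gives
\[
\bR_{\bu,\bv}(t_1+h_1,t_2+h_2)=\Theta\big(\bz^{\bu+p\bh}\otimes\bz^{\bv-\bh}\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:approximation}
Fix an integer $\kappa\geqslant2$.
We can write $\widehat M_\ell=M'+M''$ over $\Q_p$, where
\[
\rank M'\leqslant\Big(p\kappa+\frac12\Big)\Big(2\kappa+\frac12\Big)n^4
\]
and all entries of $M''$ have $p$-adic absolute value at most $p^{-(\kappa-1)n/2+o(n)}$.
\end{lemma}

\begin{proof}
Define operators on $\cA_2$ by
\[
\nabla_1f:=f(t_1+1,t_2)-f(t_1,t_2),\qquad\nabla_2f:=f(t_1,t_2+1)-f(t_1,t_2).
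\]
Since $\|(t+1)^k-t^k\|\leqslant\rho^{k-1}$, they have operator norm at most $\rho^{-1}$.
The same bound holds for the partial derivatives.
For $\nu=1,2$, the identity
\[
\frac{\partial}{\partial t_\nu}=\sum_{j\geqslant1}\frac{(-1)^{j-1}}j\,\nabla_\nu^{\,j}
\]
holds on polynomials, and hence on $\cA_2$ by continuity.

The operators $\cD_{\ell\ba_{\bk}}$ and $\cD_{\ell\bb_{\bk'}}$ are polynomials of degree at most $D$ in the partial derivatives.
Their coefficients are $p$-adically bounded independently of $\ell$, and so are their operator norms.
Substituting the above series and using $|1/j|_p\leqslant j$, we get
\[
\cD_{\ell\ba_{\bk}}=\sum_{j_1,j_2\geqslant0}c_{j_1,j_2}\nabla_1^{j_1}\nabla_2^{j_2},\qquad|c_{j_1,j_2}|_p\leqslant C(1+j_1+j_2)^D,
\]
with $C$ independent of $\ell$ and $\bk$.
Put $G:=\kappa n$.
Let $\cD'_{\bk}$ be the part of this sum with $j_1+j_2\leqslant G$, and let $\cD''_{\bk}$ be the rest.
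Replacing $\cD_{\ell\ba_{\bk}}$ by $\cD'_{\bk}$ and by $\cD''_{\bk}$ in Definition \ref{def:M}, and multiplying by $A\Phi_n^{-1}$, we obtain matrices $M'$ and $M''$ with sum $\widehat M_\ell$.

The operator norm of $\cD''_{\bk}$ is at most $C\sup_{j>G}(1+j)^D\rho^{-j}=\rho^{-\kappa n+o(n)}$.
By \eqref{eq:norm_R} and \eqref{eq:degree}, we have $\|R_{\bx,\by}\|\leqslant\rho^n$.
Since $|A\Phi_n^{-1}|_p\leqslant1$ and $|f(\mathbf 0)|_p\leqslant\|f\|$, the entries of $M''$ are bounded by $\rho^{-(\kappa-1)n+o(n)}$, as required.

The operator $\cD'_{\bk}$ is a linear combination of translations by $(h_1,h_2)\in\Z_{\geqslant 0}^2$ with $h_1+h_2\leqslant G$.
Hence $\cD'_{\bk}\bR_{\bu,\bv}\in\mathcal V_G$.
The row of $M'$ with index $(\bk,\bu,\bv)$ is the image of this vector under the linear map
\[
\cA_2^{\Omega\times\Omega}\to\Q_p^I,\qquad(f_{\bu',\bv'})\longmapsto\Big(A\Phi_n^{-1}\big(\cD_{\ell\bb_{\bk'}}f_{\bu',\bv'}\big)(\mathbf 0)\Big)_{(\bk',\bu',\bv')\in I},
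\]
which does not depend on the row.
Therefore $\rank M'\leqslant\dim\mathcal V_G$, and Lemma \ref{lem:rank} finishes the proof.
\end{proof}

\section{Archimedean properties}
\label{sec:Archimedean}

We first bound the common factor $\Phi_n$ from below.

\begin{lemma}\label{lem:Phi}
We have $\log\Phi_n\geqslant2n\log n-(2\log s+6)n+o(n)$.
\end{lemma}

\begin{proof}
Let $\pi(x)$ be the number of primes up to $x$.
By \eqref{eq:Phi},
\[
\log\Phi_n\geqslant2n\bigg(\sum_{q\leqslant n/s}\frac{\log q}q-\frac{\log p}p\bigg)-(s+6)\,\pi\Big(\frac ns\Big)\log n .
\]
Mertens' first theorem gives $\sum_{q\leqslant x}(\log q)/q\geqslant\log x-2$, and the prime number theorem gives $\pi(n/s)\log n=n/s+o(n)$.
Hence
\[
\log\Phi_n\geqslant2n\log n-\Big(2\log s+4+\frac{2\log p}p+1+\frac6s\Big)n+o(n).
\]
Since $p\geqslant5$ and $s\geqslant18$, we have $2(\log p)/p\leqslant2/3$ and $6/s\leqslant1/3$.
\end{proof}

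\begin{lemma}\label{lem:height}
Under every embedding $K\to\mathbb C$, all entries of $\widehat M_\ell$ have absolute value at most $(e^2s)^{2n+o(n)}$.
\end{lemma}

\begin{proof}
In \eqref{eq:P_product}, the product of the six factorials is at most $n!^2$.
The remaining product has fewer than $2n$ linear factors.
Each has constant term $0$ or $1$, and its other coefficients have absolute value at most $p$.
So the Taylor coefficients of order at most $s$ of this product are $O(n^s)$.
The Taylor coefficients of $\cB$ do not depend on $\ell$.
By \eqref{eq:DD}, the entries of $M_\ell$ are therefore
\[
O\big(\ell^sn^s\,n!^2\big)=\exp\big(2n\log n-2n+o(n)\big)
\]
under every embedding.
The claim now follows from Lemma \ref{lem:Phi}.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
The hypothesis $1\leqslant d\leqslant\sqrt p/600$ implies $p\geqslant600^2>e^{12}$.
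Take
\[
\kappa:=12d,\qquad m:=\big\lfloor49\kappa\sqrt p\big\rfloor=\big\lfloor588\,d\sqrt p\big\rfloor .
\]
Then $1\leqslant m<p$.
The integer $s=12m+6$ satisfies
\[
s\leqslant7056\,d\sqrt p+6\leqslant7200\,d\sqrt p\qquad\text{and}\qquad s<12p .
\]
Suppose that the theorem is false.
Then the field $K$ of \S\ref{sec:Matrices} has degree at most $d$, and all the results above apply.

Let $\ell$ be a large prime.
By Lemmas \ref{lem:nonvanishing} and \ref{lem:integrality}, the matrix $\widehat M_\ell$ has entries in $\cO_K$ and non-zero determinant.
Write $\widehat M_\ell=M'+M''$ as in Lemma \ref{lem:approximation}.
Using $\kappa\geqslant12$, $p\geqslant 5$, $m+1\geqslant49\kappa\sqrt p$ and \eqref{eq:size}, we find
\[
\rank M'\leqslant2\cdot\frac{121}{120}\cdot\frac{49}{48}\,p\kappa^2n^4<2.06\,p\kappa^2n^4<\frac{49^2}{2\cdot576}\,p\kappa^2n^4\leqslant\frac N2 .
\]
By Lemmas \ref{lem:approximation} and \ref{lem:height}, we may apply Lemma \ref{lem:criterion} with
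\[
\varepsilon=p^{-(\kappa-1)n/2+o(n)},\qquad Q=(e^2s)^{2n+o(n)}.
\]
Take logarithms, divide by $n$ and let $\ell\to\infty$.
Since $N=O(n^4)$, we obtain
\[
\frac{\kappa-1}4\log p\leqslant2d\log(e^2s).
\]
Now $\kappa-1\geqslant11d$ and $s<12p$, so that
\[
\frac34\log p\leqslant2\log(12e^2)<9 .
\]
This contradicts $p>e^{12}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cor}]
For $p\geqslant600^2$, take $d=1$ in Theorem \ref{main_thm}.
For $5\leqslant p<600^2$ we have $p+p/\log p+5\leqslant3p\leqslant1800\sqrt p$, so the theorem of Lai, Lupu and Sprang quoted in the introduction applies.
For $p=2,3$, the number $\zeta_p(3)$ is irrational by \cite{Cal2005}.
\end{proof}

\begin{remark}
The exponent $1/2$ results from comparing the factor $(m+1)^2$ in \eqref{eq:size} with the factor $p$ in Lemma \ref{lem:rank}.
The first reflects the two variables of the beta function.
The second reflects the fact that $z_1+z_2+z_3=0$ is a curve in the projective plane.
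We do not know a product of gamma factors for which this comparison is more favourable.
In particular, our method does not give a bound for the weight that is independent of $p$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ape1979} R. Ap\'ery, \textit{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque 61 (1979), 11--13.

\bibitem{BR2001} K. Ball and T. Rivoal, \textit{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. 146 (2001), 193--207.

\bibitem{Beu2008} F. Beukers, \textit{Irrationality of some $p$-adic $L$-values}, Acta Math. Sin. (Engl. Ser.) 24 (2008), no. 4, 663--686.

\bibitem{Cal2005} F. Calegari, \textit{Irrationality of certain $p$-adic periods for small $p$}, Int. Math. Res. Not. (2005), no. 20, 1235--1249.

\bibitem{CDT2025} F. Calegari, V. Dimitrov and Y. Tang, \textit{Arithmetic holonomy bounds and effective Diophantine approximation}, Preprint (2025).

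\bibitem{Dwo1983} B. Dwork, \textit{On the Boyarsky principle}, Amer. J. Math. 105 (1983), 115--156.

\bibitem{Fau2026} A. Fauzan, \textit{$\zeta(5)$ is irrational}, Preprint, Zenodo, doi:10.5281/zenodo.22826419 (2026).

\bibitem{Fis2021} S. Fischler, \textit{Linear independence of odd zeta values using Siegel's lemma}, \texttt{arXiv:2109.10136} (2021).

\bibitem{FLSZ2026} S. Fischler, L. Lai, J. Sprang and W. Zudilin, \textit{Many more odd zeta values are irrational}, \texttt{arXiv:2611.16156} (2026).

\bibitem{KP2026} M. Kawashima and A. Po\"els, \textit{A linear independence criterion for $p$-adic Hurwitz zeta values at odd integers}, \texttt{arXiv:2610.15525} (2026).

\bibitem{Lai2026} L. Lai, \textit{The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$}, \texttt{arXiv:2610.06838} (2026).

\bibitem{LLS2025} L. Lai, C. Lupu and J. Sprang, \textit{On the irrationality of certain $p$-adic zeta values}, \texttt{arXiv:2505.23088} (2025).

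\bibitem{LS2023} L. Lai and J. Sprang, \textit{Many $p$-adic odd zeta values are irrational}, \texttt{arXiv:2306.10393} (2023).

\bibitem{LSZ2025} L. Lai, J. Sprang and W. Zudilin, \textit{A note on the irrationality of $\zeta_2(5)$}, \texttt{arXiv:2505.05005} (2025).

\bibitem{Riv2000} T. Rivoal, \textit{La fonction z\^eta de Riemann prend une infinit\'e de valeurs irrationnelles aux entiers impairs}, C. R. Acad. Sci. Paris S\'er. I Math. 331 (2000), no. 4, 267--270.

\bibitem{Rob2000} A.\,M. Robert, \textit{A course in $p$-adic analysis}, Graduate Texts in Mathematics 198, Springer-Verlag, New York, 2000.

\bibitem{Spr2020} J. Sprang, \textit{Linear independence result for $p$-adic $L$-values}, Duke Math. J. 169 (2020), no. 18, 3439--3476.

\bibitem{Zud2001} W. Zudilin, \textit{One of the numbers $\zeta(5)$, $\zeta(7)$, $\zeta(9)$, $\zeta(11)$ is irrational}, Russian Math. Surveys 56 (2001), 774--776.

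\bibitem{Zud2017} W. Zudilin, \textit{A determinantal approach to irrationality}, Constr. Approx. 45 (2017), 301--310.

\end{thebibliography}
\end{document}
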